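\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{tikz}
\usepackage[letterpaper, top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}{\mathcal}
\newcommand{\conv}{\mathrm{conv}}

\title{Facing Edges and a Short Proof of a\\ Quadratic Lower Bound for Empty Pentagons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a set of $n$ points in general position in the plane, and let $P$ be the set of its empty convex pentagons. We show that, for any set $D$ of edges, only $O(|D|+|P|)$ empty triangles have a side in $D$. Starting from the sides of the pentagons and applying this estimate fifteen times, we reach a constant fraction of all edges. Hence $|P|=\Omega(n^2)$.

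This gives a short proof of the $\Omega(n^{3/2})$ bound of Nicol\'as and of the $\Omega(n^{20/11})$ bound of Astudillo-Marb\'an and Sol\'e-Pi, and it determines the order of the minimum number of empty pentagons. The only outside result used in the proof is Harborth's theorem that ten points contain an empty pentagon.
\end{abstract}

\section{Introduction}

A convex polygon with vertices in a planar point set $S$ is empty if no point of $S$ lies in its interior. Write $f_k(n)$ for the least number of empty convex $k$-gons in a set of $n$ points in general position. Erd\H{o}s~\cite{Erdos1978} asked for which $k$ this number is eventually positive. The answer is yes for $k=5$, by Harborth~\cite{Harborth1978}, and for $k=6$, by Nicol\'as~\cite{Nicolas2007} and Gerken~\cite{Gerken2008}. It is no for $k\geq 7$, by Horton~\cite{Horton1983}.

Both $f_3$ and $f_4$ grow quadratically~\cite{Barany1987}, and the same has long been conjectured for $f_5$. The best upper bound, $f_5(n)\leq 1.0207n^2+o(n^2)$, is due to B\'ar\'any and Valtr~\cite{Barany2004}. The first superlinear lower bound, $\Omega(n\log^{4/5}n)$, was found with computer assistance by Aichholzer et al.~\cite{Aichholzer2020}. Two polynomial improvements appeared in 2026. Astudillo-Marb\'an and Sol\'e-Pi~\cite{Astudillo2026} proved $\Omega(n^{20/11})$ by analyzing an assignment of pentagons to the points of the convex layers. Nicol\'as~\cite{Nicolas2026} proved $\Omega(n^{3/2})$ by combining a strengthening of Harborth's theorem, a structure theory for certain convex chains called $C$-sets, and a weighted count of blocked diagonals.

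Here we give a shorter argument, which also yields the conjectured bound $f_5(n)=\Omega(n^2)$ (Theorem~\ref{main}). Its main step (Corollary~\ref{expansion}) says that when pentagons are scarce, a small set of edges supports few empty triangles. The reason is as follows. An edge that supports many empty triangles either supports many pentagons or faces a long convex chain. From each of its own vertices, such a chain spans many convex hexagons, and at least half of the hexagons we collect at any one vertex have disjoint interiors. Finally, hexagons of this kind can be charged to empty pentagons with bounded multiplicity.

Several ingredients have earlier sources. Both \cite{Astudillo2026} and \cite{Nicolas2026} apply Harborth's theorem to blocks of points that are consecutive around a given point, and both observe that the points seeing an edge are in convex position unless they create pentagons. Our chains are pieces of the $C$-sets of \cite{Nicolas2026}. Lemma~\ref{visibility} is a variant of Theorem~1 of that paper, and Lemma~\ref{nesting} is in the spirit of its Theorem~5, which treats a different family of chains. Pairs of edges that bound an empty wedge were studied by Pinchasi, Radoi\v{c}i\'c and Sharir~\cite{Pinchasi2006}, and sectors are used as in \cite{Aichholzer2020}. Passing to a minimal convex polygon is a standard way to find an empty pentagon; see, for instance, \cite{Abel2011}. That $m$ points in convex position force $\Omega(m^2)$ empty pentagons was shown in \cite[Section~2]{Astudillo2026}. Our Theorem~\ref{hexagons} is a local form of this fact, which can be summed over overlapping convex sets. None of these results is assumed below.

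\section{Visibility Sets and Maximal Quadrilaterals}

Fix a set $S$ of $n$ points in the plane, no three on a line, and let $P$ be the set of its empty convex pentagons. After a small perturbation, we may assume that no two lines spanned by $S$ are parallel and that none is horizontal. All polygons are convex and have their vertices in $S$.

Let $E$ be the set of oriented edges between points of $S$. For $e=(a,b)\in E$, let $\mc{L}(e)$ be the line through $e$ and let $\mc{H}^+(e)$ be the open half-plane to its left. The \emph{visibility set} $V(e)$ consists of the points $x\in S\cap\mc{H}^+(e)$ for which the triangle $abx$ is empty.

The \emph{sector} of a polygon $Q$ at a side $s$ is the open region on the outer side of $s$ and on the inner side of the two neighboring sides. Suppose $Q$ is empty and this sector contains a point of $S$. Then such a point closest to the line of $s$ extends $Q$ to an empty polygon with one more vertex.

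Call an empty quadrilateral \emph{maximal} if its vertices are not four of the vertices of a pentagon in $P$. At most $5|P|$ empty quadrilaterals are not maximal, and the sectors of a maximal one contain no point of $S$.

Two edges $e,f\in E$ \emph{face} each other if the endpoints of each lie to the left of the other and
\[S\cap\mc{H}^+(e)\cap\mc{H}^+(f)=\emptyset.\]
Let $\deg(e)$ be the number of edges facing $e$. Opposite sides of a maximal quadrilateral, oriented counterclockwise, face each other. Indeed, a point to the left of both lies in the quadrilateral or in the sector at one of the two remaining sides.

The next two proofs share an observation. If $x,y\in V(a,b)$ and $\angle bay<\angle bax$, then $y$ lies in the sector of the triangle $abx$ at $bx$, since otherwise it would lie inside this empty triangle.

\begin{lemma}\label{three}
The vertices of an empty triangle belong to at most three maximal quadrilaterals.
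\end{lemma}

\begin{proof}
Suppose the triangle $avb$ extends across the side $ab$ to two empty quadrilaterals $avbx$ and $avby$, where $\angle bay<\angle bax$. Then $y$ lies in the sector of $abx$ at $bx$, and it lies on the inner side of $vb$. So $y$ is in the sector of $avbx$ at $bx$, and $avbx$ is not maximal. Thus there is at most one maximal extension across each side.
\end{proof}

\begin{lemma}\label{visibility}
For every $D\subseteq E$, $\sum_{e\in D}|V(e)|\leq |D|+20|P|+\sum_{e\in D}\deg(e)$.
\end{lemma}

\begin{proof}
Let $e=(a,b)$. For every $x\in V(e)$ except the one minimizing $\angle bax$, the sector of $abx$ at $bx$ contains a point of $S$, so there is an empty quadrilateral $abzx$. Different points $x$ give different quadrilaterals. At most $\deg(e)$ of these are maximal, since in that case $(z,x)$ faces $e$. As $e$ ranges over $D$, each of the at most $5|P|$ nonmaximal quadrilaterals occurs at most four times.
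\end{proof}

\section{Convex Hexagons with a Given Vertex}

Call two empty polygons \emph{adjacent} if they have at least three vertices in common. Let $\mc{F}_1$ be the set of empty quadrilaterals adjacent to a pentagon in $P$, and let $\mc{F}_2$ be the set of empty quadrilaterals adjacent to a member of $\mc{F}_1$. Every nonmaximal empty quadrilateral is in $\mc{F}_1$, and $\mc{F}_1\subseteq\mc{F}_2$. Counting the nonmaximal members first and the maximal ones by Lemma~\ref{three}, we get
\[|\mc{F}_1|\leq 5|P|+3\cdot 10|P|=35|P|,\qquad |\mc{F}_2|\leq 5|P|+3\cdot 4|\mc{F}_1|\leq 425|P|.\]

\begin{theorem}\label{hexagons}
For each $p\in S$, let $\mc{G}_p$ be a family of convex hexagons, not necessarily empty, that have $p$ as a vertex and have pairwise disjoint interiors. Then $\sum_{p\in S}|\mc{G}_p|\leq 1700|P|$.
\end{theorem}

\begin{proof}
We show that every convex hexagon $G$ with vertex $p$ contains a member of $\mc{F}_2$ with vertex $p$. This suffices: different hexagons of $\mc{G}_p$ then give different quadrilaterals, so the sum is at most $4|\mc{F}_2|$.

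We may assume that $G$ contains no smaller convex hexagon with vertex $p$. List its vertices counterclockwise as $p,c_1,\ldots,c_5$, and let $I$ be the set of points of $S$ in its interior. If $|I|\leq 1$, then one of the quadrilaterals $pc_1c_2c_3$ and $pc_3c_4c_5$ is empty. It is not maximal, because its sector at $pc_3$ contains the other two vertices of $G$, and we are done.

Suppose $|I|\geq 2$, and let $p,q,q'$ be consecutive vertices of $\conv(I\cup\{p\})$ in counterclockwise order. The triangles $pc_1c_2$ and $c_1c_2c_3$ are empty, since a point inside one of them could replace $c_1$ or $c_2$ in $G$. Hence
\[F=pc_1c_2q\qquad\text{and}\qquad F'=c_1c_2c_3q\]
are convex quadrilaterals. Moreover $F$ is empty, because no point of $I$ lies to the right of $(p,q)$. We claim that $F\in\mc{F}_2$.

If $c_2$ lies to the left of $(q,q')$, then $q'$ is in the sector of $F$ at $qp$, so $F$ is not maximal.

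Now let $c_2$ lie to the right of $(q,q')$. At least three vertices of $G$ lie on that side. Otherwise four vertices on the left, one of them $p$, would form a smaller convex hexagon with $q$ and $q'$. The vertices on the right are consecutive and do not include $p$, so they include $c_2$, $c_3$, and one of $c_1$, $c_4$. These three points form a convex pentagon with $q$ and $q'$, and this pentagon is empty because no point of $I$ lies to the right of $(q,q')$. The quadrilateral $F'$ is the union of the triangle $c_1c_2q$ of $F$ and the triangle $c_2c_3q$ of the pentagon. So $F'$ is empty and adjacent to both, which gives $F'\in\mc{F}_1$ and $F\in\mc{F}_2$.
\end{proof}

\section{Facing Edges and Their Tails}

It remains to bound the degrees in Lemma~\ref{visibility}. For $e\in E$, put $R(e)=\conv(S\cap\mc{H}^+(e))$. The edges facing $e$ are exactly the sides of $R(e)$, oriented clockwise, that have both endpoints of $e$ on their outer side. (A segment is regarded as having two sides.)

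The boundary of $R(e)$ consists of two paths that run from the vertex nearest to $\mc{L}(e)$ to the vertex farthest from it. On each path, the sides facing $e$ form an initial segment. This is because, by convexity, the part of $\mc{L}(e)$ on the outer side of a side is a ray that shrinks as we advance along the path.

If $f$ faces $e$, the \emph{tail} $T(e,f)$ is the part of the path containing $f$ that begins with $f$ and ends with the last side facing $e$. Let $r(e,f)$ be its number of sides. As there are only two paths,
\begin{equation}\label{twice}
\text{for fixed $e$, each value of $r(e,f)$ is taken by at most two edges $f$.}
\end{equation}

\begin{figure}[tbp]
\centering
\begin{tikzpicture}[scale=.95]
\filldraw[fill=gray!15] (1,.5)--(2.2,.7)--(3.2,1.1)--(4,1.7)--(4.5,2.4)--(4.6,3.1)--(3,3.6)--(.3,2.6)--(.1,1.3)--cycle;
\draw[dashed] (-.5,0)--(7,0) node[right]{$\mc{L}(e)$};
\draw[very thick,->] (5.2,0)--(6.2,0) node[midway,below]{$e$};
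\draw[ultra thick] (2.2,.7)--(3.2,1.1)--(4,1.7)--(4.5,2.4)--(4.6,3.1);
\foreach \x/\y in {1/.5,2.2/.7,3.2/1.1,4/1.7,4.5/2.4,4.6/3.1,3/3.6,.3/2.6,.1/1.3,5.2/0,6.2/0}
  \fill (\x,\y) circle (2pt);
\node[below] at (2.2,.65) {$p$};
\node[below right] at (3.2,1.1) {$a_1$};
\node[below right] at (4,1.7) {$a_2$};
\node[right] at (4.5,2.4) {$a_3$};
\node[right] at (4.6,3.1) {$a_4$};
\node at (2.2,2.1) {$R(e)$};
\end{tikzpicture}
\caption{The left tail $T(e,f)$ for $f=(a_1,p)$. Here $r(e,f)=4$ and $\deg(e)=5$.}
\label{tailfigure}
\end{figure}

A tail is a \emph{left} or a \emph{right} tail according as $R(e)$ lies to its left or to its right; see Figure~\ref{tailfigure}. Along a left tail $T(e,f)=pa_1\cdots a_t$, the distance from $\mc{L}(e)$ increases, and the edges $f=(a_1,p),(a_2,a_1),\ldots,(a_t,a_{t-1})$ all face $e$. The rays $pa_1,\ldots,pa_t$ turn counterclockwise through less than $\pi$. The \emph{cone} of the tail is the region they sweep, with the ray $pa_1$ included and the ray $pa_t$ excluded.

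\begin{lemma}\label{nesting}
Let $pa_1\cdots a_t$ and $pb_1\cdots b_s$ be left tails with $b_1\in\mc{H}^+(p,a_1)$. Then none of $a_1,\ldots,a_{t-1}$ lies in the cone of $pb_1\cdots b_s$.
\end{lemma}

\begin{proof}
Let the two tails lie on $R(e)$ and $R(e')$, respectively, and suppose that $a_i$ lies in the cone for some $i<t$. Choose coordinates with $p$ at the origin and $a_i$ on the positive $y$-axis, and choose $j\geq 1$ with $x(b_j)\geq 0>x(b_{j+1})$. Since $b_1\in\mc{H}^+(p,a_1)$, we have $i>1$, so $x(a_{i+1})<0<x(a_1)$. Put
\[g=(a_{i+1},a_i)\qquad\text{and}\qquad g'=(b_{j+1},b_j).\]
The upward direction lies between the directions $pb_j$ and $pb_{j+1}$ and equals the direction $pa_i$, so it leads away from both $\mc{L}(e')$ and $\mc{L}(e)$. These two lines therefore pass below $p$, while $g$ and $g'$ pass above $p$. For all four edges, $\mc{H}^+$ is the upper half-plane.

Identify each of the four edges with the linear function whose graph contains it. The differences $g-e$ and $g'-e'$ are positive at $0$. They are decreasing, because the tails traverse $g$ and $g'$ from right to left. Since $g$ faces $e$ and $g'$ faces $e'$,
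\begin{equation}\label{wedges}
\text{no point of $S$ lies above both $e$ and $g$, or above both $e'$ and $g'$.}
\end{equation}
Let $z$ be an endpoint of $e'$. We contradict \eqref{wedges} by showing that $z$ lies above $g$ and above $e$.

The point $a_i$ is above $e'$, hence not above $g'$, so $g'\geq g$ at $0$. The point $b_{j+1}$ lies in the region $x<0$, where $g>e$, so by \eqref{wedges} it is not above $g$. Thus $g'\leq g$ at a negative value of $x$, and it follows that $g'\geq g$ for all $x\geq 0$. Now $z$ lies on $e'$ and above $g'$, which forces $x(z)>0$. Therefore $z$ is above $g$.

The point $a_1$ is above $e$, hence not above $g$, so $g>e$ for all $x\leq x(a_1)$. Thus $z$ is above $e$ if $x(z)\leq x(a_1)$. Suppose $x(z)>x(a_1)$. The point $a_1$ is on the outer side of the side $pb_1$ of $R(e')$, so it is not above $e'$, whereas $p$ is. Hence, beyond $a_1$, the line of $e'$ runs above the ray $pa_1$. This ray leads away from $\mc{L}(e)$, so again $z$ is above $e$.
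\end{proof}

For $f\in E$, let $t(f)$ be the largest value of $r(e,f)$ over the edges $e$ facing $f$, with $t(f)=0$ if there are none.

\begin{theorem}\label{tails}
$\displaystyle\sum_{f:\,t(f)\geq 10}t(f)\leq 54400|P|$.
\end{theorem}

\begin{proof}
For each $f$ in the sum, choose one tail $T(e,f)$ with $t(f)$ sides. By reflection, it suffices to show that the chosen left tails have at most $27200|P|$ sides in total.

Fix $p$ and consider the chosen left tails that start at $p$. Their first sides are distinct. From each such tail $pa_1\cdots a_t$, form the convex hexagons
\[p\,a_{4k-3}\,a_{4k-2}\,a_{4k-1}\,a_{4k}\,a_{4k+1},\qquad 1\leq k\leq\lfloor (t-2)/4\rfloor .\]
None of them uses $a_t$. Since $t\geq 10$, their number is at least two and at least $t/8$. By the \emph{angle} of a hexagon we mean the open region between the two rays from $p$ along its sides. The angles coming from one tail are disjoint and lie in its cone.

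Suppose that an angle $\alpha$ of one tail $pa_1\cdots a_t$ meets an angle of another tail $pb_1\cdots b_s$, where the names are chosen so that $b_1\in\mc{H}^+(p,a_1)$. By Lemma~\ref{nesting}, the cone of the second tail contains neither of the rays bounding $\alpha$. Hence this cone, and with it every angle of the second tail, lies inside $\alpha$.

The angles at $p$ therefore form a forest under inclusion. If $\beta$ is a child of $\alpha$, then $\alpha$ also contains another angle from the tail of $\beta$, and that angle is disjoint from $\beta$. So every angle that is not a leaf has at least two children, and at least half of the angles are leaves.

Let $\mc{G}_p$ consist of the hexagons whose angles are leaves. They have disjoint interiors, and the chosen left tails starting at $p$ have at most $16|\mc{G}_p|$ sides in total. Summing over $p$ and applying Theorem~\ref{hexagons} gives the bound $16\cdot 1700|P|=27200|P|$.
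\end{proof}

\begin{corollary}\label{expansion}
For every $D\subseteq E$, $\sum_{e\in D}|V(e)|\leq 19|D|+2^{18}|P|$.
\end{corollary}

\begin{proof}
Call an unordered pair $\{e,f\}$ of facing edges \emph{long} if $r(e,f)\geq 10$ or $r(f,e)\geq 10$. Name the edges of a long pair so that $r(e,f)\geq r(f,e)$. Then $t(f)\geq 10$ and $r(f,e)\leq t(f)$. By \eqref{twice}, applied to the fixed edge $f$, the last inequality leaves at most $2t(f)$ choices for $e$. So Theorem~\ref{tails} shows that there are at most $108800|P|$ long pairs.

By \eqref{twice} again, every edge belongs to at most $18$ facing pairs that are not long. Hence $\sum_{e\in D}\deg(e)\leq 18|D|+217600|P|$, and the claim follows from Lemma~\ref{visibility}.
\end{proof}

\section{The $\Omega(n^2)$ Lower Bound for Pentagons}

We now use Harborth's theorem~\cite{Harborth1978}: every set of ten points in general position in the plane contains an empty convex pentagon. It implies that a constant fraction of the edges can be reached from a pentagon by crossing a bounded number of empty triangles, while Corollary~\ref{expansion} allows only $O(|P|)$ such edges.

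\begin{theorem}\label{main}
If $n\geq 10$, then $|P|>2^{-128}n^2$. In particular, $|P|>2^{-128}n^{3/2}$.
\end{theorem}

\begin{proof}
Let $D_0$ consist of the sides of the pentagons in $P$, and let $D_{k+1}$ consist of the sides of all empty triangles that have a side in $D_k$. Here every side is taken with both orientations. Every edge is a side of some empty triangle, so $D_k\subseteq D_{k+1}$. We have $|D_0|\leq 10|P|$ and, by Corollary~\ref{expansion},
\[|D_{k+1}|\leq 6\sum_{e\in D_k}|V(e)|\leq 114|D_k|+12\cdot 2^{17}|P|.\]
By induction $|D_k|\leq 2^{7k+17}|P|$, so $|D_{15}|\leq 2^{122}|P|$.

Let $p\in S$ have exactly $i$ points of $S$ below it. Sort these points by angle around $p$, and form $\lfloor i/9\rfloor$ disjoint blocks of nine consecutive points. Let $W$ be one block together with $p$. The convex hull of $W$ contains no other point of $S$, so a polygon that is empty in $W$ is empty in $S$. By Harborth's theorem, some segment between two points of $W$ is a side of a pentagon in $P$. Extend this segment to a triangulation of $W$. The triangulation has at most $2\cdot 10-5=15$ triangles, all empty, and they are connected through common sides. Hence all of its edges lie in $D_{15}$. In particular, $(p,w)\in D_{15}$ for some $w$ in the block.

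Different choices of $p$ and of the block give different edges $(p,w)$. Therefore
\[2^{122}|P|\geq |D_{15}|\geq\sum_{i=0}^{n-1}\left\lfloor \frac{i}{9}\right\rfloor\geq\frac{n(n-17)}{18}.\]
For $n\geq 34$, the right side is at least $n^2/36$, and the theorem follows. For $10\leq n<34$, it follows from $|P|\geq 1$.
\end{proof}

Together with the upper bound in \cite{Barany2004}, this shows that $f_5(n)=\Theta(n^2)$. Our constant is very far from the constant in that upper bound, mostly because of the fifteen iterations. The argument gives no new information about the number of empty hexagons.

\end{document}
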